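# Projective manifolds of dual defect at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a smooth complex projective variety whose dual variety has codimension $k+1$. We study the jumping set of the map from the conormal variety onto the dual variety, and deduce that $X$ is a scroll whenever $k\ge5$. We then classify, in every dimension and codimension, the manifolds with $k\ge3$. Besides scrolls, only the spinor tenfold, its smooth hyperplane sections and fibrations in spinor tenfolds over a curve occur. In particular, the conjecture of Ionescu and Russo on dual defective manifolds holds for $k\ge3$.

## Introduction

Let $X\subsetneq\mathbb P^N$ be a smooth irreducible nondegenerate complex projective variety of dimension $n$. The hyperplanes cutting a singular divisor on $X$ form the *dual variety* $X^\vee$, and $k=N-1-\dim X^\vee$ is the *defect* of $X$. A general reference is [T]. Scrolls realize every positive value of $k$, and a theorem of Beltrametti, Fania and Sommese [BFS] reduces the other cases to manifolds whose Picard group is generated by the hyperplane class. Few of these are known to have positive defect: the Grassmannians $G(2,2s+1)$, of defect two, the spinor tenfold $\mathbb S\subset\mathbb P^{15}$, of defect four, and some of their linear sections. It is a classical problem to decide whether there are others, and in particular whether the defect of a non-scroll can exceed four.

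Earlier results restrict $k$ in terms of the dimension or the codimension. Ein [E1], [E2] proved that $X$ is a scroll if $k\ge n/2$, and dimensions up to ten are treated in [BFS]. For cyclic Picard group, Ionescu and Russo [IR3] obtained $k\le(n+2)/3$ and conjectured that the entry loci of $X$ are unions of quadrics. Recently Fedorov [F] proved Zak's inequality $k\ge n-2\operatorname{codim}X+2$ for $k>0$, and classified the manifolds with smooth dual. A revised version of [F] proves that $k=0$ when $n>2\operatorname{codim}X$. It also has a section on bounds for cyclic Picard group, which we have not been able to compare with (2.3) below.

Here we solve the problem for $k\ge3$, with no assumption on $n$ or $N$, see (4.4). Lanteri and Muñoz [LM] study a discriminant by combining biduality with the *jumping sets* of a morphism, the loci where its differential drops rank. We consider such a locus on the dual side. In Section 1 we show that the morphism from the conormal variety to $X^\vee$ does not jump along a divisor when the Picard group is cyclic. So the general pencil of quadrics in the second fundamental form has constant rank.

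In Section 2 such a pencil yields an identity between Chern characters on the variety $\mathcal L$ of lines through a general point of $X$. For $k\ge3$ it produces a nonzero primitive class in $H^4(\mathcal L)$, and Barth's theorem gives $k\le4$. The self-duality behind the identity goes back to [E1]. Its relation with spaces of quadrics of constant rank is studied in [IL], and a comparison of Chern characters is used in [F] when $X^\vee$ is smooth.

Section 3 relates primitive classes to entry loci, through a numerical form of Barth's theorem in the spirit of [ArC]. In Section 4 we use it to identify $\mathcal L$, and then $X$, for $k=3,4$. The last section comments on defects one and two, which we do not settle.

## 0. Background material

The ground field is $\mathbb C$ and cohomology has rational coefficients. Projective bundles parameterize lines. On any embedded variety $h$ is the hyperplane class, and a class is *standard* if it is a multiple of a power of $h$. We write $\hat TY$ for the bundle of affine tangent spaces of $Y$. A *scroll* is a projective bundle over a smooth variety, with linearly embedded fibres.

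**(0.0)** $X\subsetneq\mathbb P^N$ is smooth, irreducible and nondegenerate, of dimension $n$ and defect $k>0$. We call $X$ *cyclic* if $\operatorname{Pic}X=\mathbb Zh$.

**(0.1)** The conormal variety $\mathcal C$ of pairs $(x,H)$, with $H$ tangent to $X$ at $x$, is a $\mathbb P^{N-n-1}$-bundle over $X$. By biduality it is also the conormal variety of $X^\vee$ in $\mathbb P(T^*\mathbb P^{N\vee})$. Let $\phi:\mathcal C\to X^\vee$ be the projection. The kernel of $d\phi$ at $(x,H)$ is the kernel of the Hessian $Q_H$ of the section $X\cap H$ at $x$. This is a quadratic form on $T_xX$, linear in the equation of $H$. The *jumping set* is
$$\mathcal J=\{(x,H)\in\mathcal C:\ \dim\ker Q_H>k\}.$$

The general fibre of $\phi$ is a linear space $\mathbb P^k\subset X$ disjoint from $\mathcal J$. Moreover $n-k=2e$ with $e\ge1$ an integer, and the lines of this $\mathbb P^k$ have anticanonical degree $i=e+k+1$ [E1]. Finally $N-n\ge k+1$ [Z].

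**(0.2)** There is a contraction $X\to W$ of fibre type whose general fibre $F$ has $\operatorname{Pic}F=\mathbb Zh$ and defect $k+\dim W$ [BFS]. Here a linear space has defect equal to its dimension. If $F$ is linear, then $X$ is a scroll over $W$ [E2, Thm. 1.7].

**(0.3)** Let $X$ be cyclic, so that $-K_X=ih$, and let $x\in X$ be general. The lines through $x$ form a smooth variety $\mathcal L\subset\mathbb P(T_xX)=\mathbb P^{n-1}$, of dimension $r=e+k-1$ and codimension $e$. As $2r\ge n-1$, it is irreducible and nondegenerate, see [H, Thm. 2.5] and [IR3].

Every Hessian at $x$ vanishes on $\mathcal L$, and the general one has rank $2e$. Hence $e\ge2$. By the Barth–Larsen theorem [La, §3.2], $H^j(\mathbb P^{n-1},\mathbb Z)\to H^j(\mathcal L,\mathbb Z)$ is bijective for $j\le k-1$. We put
$$\mathcal N=(T_xX\otimes\mathcal O_{\mathcal L})/\hat T\mathcal L .$$

**(0.4)** The *secant defect* of a smooth nondegenerate $m$-fold $Y$ is $\delta(Y)=2m+1-\dim\operatorname{Sec}Y$. The *entry locus* of a general $z\in\operatorname{Sec}Y$ is traced on $Y$ by the secant lines through $z$. One calls $Y$ *LQEL of type* $\delta=\delta(Y)$ if this locus is a union of $\delta$-dimensional quadrics, and *QEL* if it is a single quadric.

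Let $Y$ be LQEL of type $\delta\ge3$. By [R, Thm. 2.3], $Y$ is Fano with $\operatorname{Pic}Y=\mathbb Zh$, and its lines through a general point form a QEL manifold of type $\delta-2$ whose secant variety is $\mathbb P^{m-1}$.

**(0.5)** Let $M$ be QEL of type 1 or 2, with Picard number at least two, and suppose that $\operatorname{Sec}M$ is the ambient space. Then $M$ is linearly normal [IR2] and conic-connected. By [IR1, Thm. 2.2] it is one of the following:

- a Segre product $\mathbb P^a\times\mathbb P^b$;
- a hyperplane section of such a product, with $a,b\ge2$;
- the blow-up of a projective space along a linear subspace, embedded by quadrics.

Comparing ambient dimensions, $M$ is $\mathbb P^1\times\mathbb P^b\subset\mathbb P^{2b+1}$ in type 2. In type 1 it is a smooth hyperplane section of this variety, with $b\ge2$.

**(0.6)** Suppose that a Fano manifold of Picard number one has, at a general point, one of the last two varieties as its variety of minimal rational tangents. Then it is isomorphic to $G(2,b+3)$ in the first case [Mo], and to a smooth hyperplane section of $G(2,b+3)$ in the second [HL].

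## 1. The jumping set of the conormal variety

Let $\nu:Z\to X^\vee$ be the normalization and write $\phi=\nu\circ\psi$. The line bundle $\nu^*\mathcal O(1)$ is ample and spanned, and the next proof shows that its first jumping set, in the sense of [LM], contains no divisor. This fails for $k=0$, as the cusps of the dual of a plane cubic show.

**(1.1) Lemma.** *Let $X$ be as in (0.0). Then $\psi(\mathcal J)$ has codimension at least two in $Z$.*

*Proof.* We know that $\psi(\mathcal J)\ne Z$. Suppose it contains a prime divisor $\Delta$. At a general point of $\Delta$, both $Z$ and $\Delta$ are smooth and $\nu|_\Delta$ is an immersion. So we can find analytic coordinates $(t,u)$ on an open set $U\subset Z$, with $\Delta\cap U=\{t=0\}$, and $(u,y_0,\dots,y_{k+1})$ on $\mathbb P^{N\vee}$, such that
$$\nu(t,u)=(u,\ t^\mu,\ f_1,\dots,f_{k+1}),\qquad \mu\ge1,\quad f_j\in(t^{\mu+1}).$$
To obtain them, take local equations $y_j$ of $\nu(\Delta)$, let $y_0$ have minimal order along $\Delta$, and subtract multiples $a_j(u)y_0$ from the others.

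For $t\ne0$, the covector $\sum\omega_a\,du_a+\sum\eta_j\,dy_j$ kills the image of $d\nu$ exactly when
$$\eta_0=-\sum_{j\ge1}\eta_j\frac{\partial_tf_j}{\mu t^{\mu-1}},\qquad \omega_a=-\sum_{j\ge1}\eta_j\,\partial_{u_a}f_j .\tag{1.1.1}$$
These expressions are holomorphic at $t=0$. Regarding $(\eta_1:\dots:\eta_{k+1})$ as a point of $\mathbb P^k$, they define
$$\chi:U\times\mathbb P^k\longrightarrow\mathbb P(T^*\mathbb P^{N\vee}).$$
By biduality $\chi$ takes values in $\mathcal C$, and $\psi\circ\chi$ is the projection to $U$. Thus $\chi$ is injective, proper over $U$, and has dense image in $\psi^{-1}(U)$. It is therefore a holomorphic bijection between the manifolds $U\times\mathbb P^k$ and $\psi^{-1}(U)$, hence an isomorphism. In particular $\chi$ is an immersion.

If $\mu=1$, it follows that $\phi$ has maximal rank on $\psi^{-1}(U)$, against the choice of $\Delta$. Let $\mu\ge2$. At $t=0$ the $t$-derivatives of $\nu$ and of the $\omega_a$ vanish, while $\partial_t\eta_0$ is a linear form in $\eta_1,\dots,\eta_{k+1}$. Since $k\ge1$, this form has a zero on $\mathbb P^k$. At that point $d\chi(\partial_t)=0$, a contradiction. ∎

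**(1.2) Proposition.** *Let $X$ be cyclic. Then $\mathcal J$ has codimension at least two in $\mathcal C$. Hence, for general $x\in X$, all the Hessians in a general pencil of hyperplanes tangent at $x$ have rank exactly $2e$.*

*Proof.* The group $\operatorname{Pic}\mathcal C$ is generated by $h$ and $\xi=\phi^*\mathcal O(1)$. A prime divisor $D\subset\mathcal J$ misses the general fibre $\mathbb P^k$ of $\phi$, so $D\sim a\xi$. By (1.1), a general curve section of $Z$ misses $\psi(D)$. A curve of $\mathcal C$ dominating this section is disjoint from $D$ and has positive degree with respect to $\xi$. So $a=0$, which is absurd.

For general $x$, the set $\mathcal J$ then meets the fibre $\mathbb P^{N-n-1}$ over $x$ in codimension at least two. A general line of this fibre avoids it. ∎

## 2. A bound on the defect

**(2.1) Proposition.** *Let $X$ be cyclic. There are a $\mathbb P^{k-1}$-bundle $R\to\mathbb P^1$, with fibre class $f$, and a morphism $g:R\to\mathcal L$ embedding each fibre linearly, such that*
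$$2\,g^*\mathrm{ch}_2(\mathcal N)=f\cdot g^*c_1(\mathcal N).$$

*Proof.* Take a pencil $\{Q_t\}_{t\in\mathbb P^1}$ as in (1.2). The kernels form a subbundle $\mathcal V\subset T_xX\otimes\mathcal O_{\mathbb P^1}$ of rank $k$. The quotient $\mathcal E$ has rank $2e$ and carries a nondegenerate quadratic form with values in $\mathcal O_{\mathbb P^1}(1)$.

For general $t$, the space $\mathcal V_t$ is tangent to a linear $\mathbb P^k\subset X$ through $x$, so $\mathbb P(\mathcal V_t)\subset\mathcal L$. By continuity this holds for every $t$. Put $R=\mathbb P(\mathcal V)$ and let $g$ be the natural map.

Let $v\in\mathbb P(\mathcal V_t)$. Then $\mathcal V_t\subset\hat T_v\mathcal L$. If $\gamma$ is an arc through $v$ in the cone over $\mathcal L$, differentiating $Q_t(\gamma,\gamma)=0$ twice gives
$$Q_t(\gamma',\gamma')=-Q_t(v,\gamma'')=0.$$
Thus $g^*\hat T\mathcal L/\mathcal V$ is an isotropic subbundle of rank $e$ of the pull-back $\mathcal E_R$, with quotient $g^*\mathcal N$. The quadratic form identifies it with $g^*\mathcal N^*\otimes\mathcal O(f)$, and we get
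$$0\to g^*\mathcal N^*\otimes\mathcal O(f)\to\mathcal E_R\to g^*\mathcal N\to0 .$$
Now take $\mathrm{ch}_2$. We have $\mathrm{ch}_2(\mathcal E_R)=0$ and $f^2=0$, because both classes come from a curve. ∎

**(2.2) Corollary.** *Let $X$ be cyclic with $k\ge3$. Then $\mathrm{ch}_2(\mathcal N)$ has degree zero on some plane of $\mathcal L$, and it is not standard. In particular $\mathcal L$ carries a nonzero primitive class of type $(2,2)$.*

*Proof.* The first assertion follows by restricting (2.1) to a plane in a fibre of $R$. If $\mathrm{ch}_2(\mathcal N)$ were standard, it would therefore be zero.

By (0.3), $\operatorname{Pic}\mathcal L=\mathbb Zh$, so $c_1(\mathcal N)=ah$. Here $a>0$, since $\mathcal N$ is the quotient defining the Gauss map of the nonlinear variety $\mathcal L$. Multiplying (2.1) by $g^*h^{k-2}$ would give $0=a$, a contradiction. The last assertion follows from the Lefschetz decomposition, as $H^2(\mathcal L)=\mathbb Qh$. ∎

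If $k\ge5$, then $H^4(\mathcal L)=\mathbb Qh^2$ by (0.3). Hence:

**(2.3) Theorem.** *If $X$ is cyclic, then $k\le4$.*

**(2.4) Example.** Let $\mathcal U$ be the tautological subbundle on $G=G(2,b+3)$. In the Plücker embedding, $\hat TG$ is the quotient of $\mathcal U^{\oplus(b+3)}$ by $S^2\mathcal U$. On a plane of $G$, the bundle $\mathcal U$ restricts to $\mathcal O\oplus\mathcal O(-1)$ or to $\Omega_{\mathbb P^2}(1)$. Correspondingly, $-\mathrm{ch}_2(\hat TG)$ has degree
$$\frac{2-b}{2}\qquad\text{or}\qquad\frac b2 .$$
The same values hold on a smooth hyperplane section of $G$, whose affine tangent bundle differs from $\hat TG$ by a trivial line bundle. For $b\ge1$ the value zero occurs only when $b=2$. This agrees with (2.2), since $\mathcal L=G(2,5)$ for $X=\mathbb S$.

## 3. Entry loci and primitive classes

In this section $Y\subset\mathbb P(V)$ is smooth, irreducible and nondegenerate, of dimension $m$ and codimension at least two, and $\delta=\delta(Y)$. By the trisecant lemma, a general secant line meets $Y$ in exactly two reduced points.

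Let $B$ be the blow-up of $Y\times Y$ along the diagonal, with exceptional divisor $E$. The secant and tangent lines define a rank two subbundle $\mathcal K\subset V\otimes\mathcal O_B$, with
$$0\to\mathcal O(-h_1)\to\mathcal K\to\mathcal O(E-h_2)\to0,$$
where subscripts denote pull-backs from the two factors. The smooth variety $\mathcal S=\mathbb P(\mathcal K)$ has projections $p_1,p_2$ to $Y$ and $\sigma$ to $\operatorname{Sec}Y$. Put $\zeta=\sigma^*h$. Exchanging the two points gives an involution $\iota$ of $\mathcal S$ over $\operatorname{Sec}Y$, whose fixed locus is the preimage of $E$.

**(3.1) Lemma.** *Let $\delta>0$ and let $\Sigma$ be a connected component of a general fibre $\sigma^{-1}(z)$. Then $\iota$ preserves $\Sigma$, the quotient $\bar\Sigma$ is smooth, and the map $\bar\Sigma\to\mathbb P(V/z)$ is finite and birational onto its image. Moreover:*

*(3.1.1) This image is linear if and only if $Y$ is LQEL. In this case $p_1$ embeds $\Sigma$ as a smooth quadric.*

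*(3.1.2) If $-K_Y=ih$ and $\delta=2i-m$, then $Y$ is LQEL.*

*(3.1.3) If $-K_Y=ih$ and $\delta=2i-m+1\ge3$, then $p_1$ embeds $\Sigma$ as a smooth intersection of two quadrics in a $\mathbb P^{\delta+2}$. One quadric of the pencil is a cone with vertex $z$.*

*Proof.* A line through $z\notin Y$ meets $Y$ in a finite scheme. So $p_1$ and the map to $\mathbb P(V/z)$ are finite on $\Sigma$.

The locus where $\sigma=p_1$ is a divisor of class $\zeta-h_2+E$, and similarly for $p_2$. Both divisors miss $\Sigma$, so $h_1\sim h_2\sim E$ on $\Sigma$. Call this ample class $h$. Then $\iota$ has a nonempty divisor of fixed points on $\Sigma$. Hence it preserves $\Sigma$, and $\bar\Sigma$ is smooth. If $\bar h$ is the hyperplane class of $\mathbb P(V/z)$, the double cover $\Sigma\to\bar\Sigma$ is branched along a divisor numerically equivalent to $2\bar h$. Birationality follows from the trisecant lemma.

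If $-K_Y=ih$, then
$$K_{\mathcal S}=-i(h_1+h_2)+(m-1)E-2\zeta+(h_1+h_2-E).$$
Therefore $-K_\Sigma=(2i-m)h$ and $-K_{\bar\Sigma}\equiv(2i-m+1)\bar h$. By the Kobayashi–Ochiai theorem, $(\bar\Sigma,\bar h)$ is a projective space in (3.1.2) and a quadric in (3.1.3). It is also a projective space when its image is linear, which is the case when $Y$ is LQEL.

In all these cases $\bar\Sigma\to\mathbb P(V/z)$, being finite and birational onto its image, is given by the complete system $|\bar h|$. Also $H^0(\Sigma,h)=H^0(\bar\Sigma,\bar h)\oplus\mathbb C$. Since $p_1\circ\iota\ne p_1$, the map $p_1$ is given by the complete system $|h|$. All the assertions follow. ∎

For an irreducible subvariety $D\subset Y\times Y$ other than the diagonal, let $\mathcal S_D\subset\mathcal S$ be the preimage of its strict transform.

**(3.2) Proposition.** *Let $\alpha\ne0$ be a primitive class of type $(j,j)$ on $Y$, with $2\le2j\le m$, and put $\theta=\alpha_1-\alpha_2$. Let $D$ be either $Y\times Y$ or a prime divisor of class $t(h_1+h_2)$. Then*
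$$\int_{\mathcal S_D}\theta^2\,\zeta^{\dim\mathcal S_D-2j}\ne0 .$$
*In particular, the general fibre of $\sigma|_{\mathcal S_D}$ has dimension at most $2j$, and $\delta\le2j$.*

*Proof.* The class $\theta$ restricts to zero on $E$, so $\theta\cdot E=0$. Modulo $E$, the push-forward of $\zeta^{s+1}$ to $B$ is $\sum_{a+b=s}h_1^ah_2^b$. Thus the integral equals
$$\int_D(\alpha_1^2-2\alpha_1\alpha_2+\alpha_2^2)\sum_{a+b=\dim D-2j}h_1^ah_2^b .$$
The mixed term contributes zero, because $\alpha\cdot h^{m-j}=0$. The other two terms give a positive multiple of $\int_Y\alpha^2h^{m-2j}$, which is nonzero by the Hodge–Riemann relations. ∎

If $\delta=2j$, we obtain
$$\int_\Sigma\theta^2\ne0 .\tag{3.2.1}$$
Indeed, the components of the general fibres of $\sigma$ form an irreducible family, so they all give the same integral.

**(3.3) Proposition.** *Suppose that $-K_Y=ih$ and $\delta=2i-m+1=6$. Then $Y$ has no nonzero primitive class of type $(3,3)$.*

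*Proof.* Choose a dense open set $U\subset\operatorname{Sec}Y\setminus Y$ over which $\sigma$ is smooth and (3.1.3) holds. We also require that the general secant line in each component of each fibre meets $Y$ in exactly two reduced points. Call these components *good* and identify them with their images under $p_1$.

A good $\Sigma$ spans a space $\Pi=\mathbb P^8$. It determines the point $z$ up to finitely many choices, since $z$ is one of the nine vertices of its pencil of quadrics. We first observe:

(3.3.1) No irreducible hypersurface $Y'$ of a linear space containing $\Pi$ satisfies $\Sigma\subset Y'\subset Y$.

Indeed, intersecting with a general secant line of $\Sigma$ through $z$ shows that $Y'$ would be a quadric. Then $\dim\sigma^{-1}(z)\ge\dim Y'\ge7$, which is false.

We now show that a good $\Sigma$ is a hyperplane section of a subvariety of $Y$. Let $w\in\Pi\cap U$ be different from the vertices. Let $H_w\subset\Pi$ be the tangent hyperplane at $w$ to the quadric of the pencil passing through $w$. The secant lines of $\Sigma$ through $w$ trace $\Sigma\cap H_w$, which is irreducible and spans $H_w$. So $\Sigma\cap H_w$ lies in a good component $\Sigma(w)$ of $\sigma^{-1}(w)$, whose span $\Pi(w)$ contains $H_w$.

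For general $w$ we have $\Pi(w)\ne\Pi$. Otherwise the varieties $\Sigma(w)$, which move with $w$, would sweep out a hypersurface of $\Pi$, against (3.3.1). Thus $P(w)=\langle\Pi,\Pi(w)\rangle$ is a $\mathbb P^9$.

Fix a general $w$, put $\Sigma'=\Sigma(w)$ and $\Pi'=\Pi(w)$, and take a general $u\in H_w$. The construction applies to $u$ both in $\Sigma$ and in $\Sigma'$, giving hyperplanes $H_u\subset\Pi$ and $H'_u\subset\Pi'$. It produces the same good component $\Sigma(u)$ in both cases, since $u$ lies on a secant line of $\Sigma\cap H_w=\Sigma'\cap H_w$.

By generic smoothness of the pencil restricted to $H_w$, both $H_u$ and $H'_u$ differ from $H_w=\Pi\cap\Pi'$. Hence
$$\Pi(u)=\langle H_u,H'_u\rangle\subset P(w),\qquad \Pi(u)\ne\Pi,\Pi' .\tag{3.3.2}$$
So the rational map $w\mapsto P(w)$ is constant along $H_w$. It is then constant along the two distinct hyperplanes $H_w$ and $H_u$ through the general point $u$ of $\Pi$, and so it is constant. Call its value $P$.

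By (3.3.2), the $\mathbb P^9$ attached in the same way to $\Sigma'$ is $\langle\Pi',\Pi(u)\rangle=P$. The spaces $\Pi'$ fill $P$. Repeating the construction on the varieties $\Sigma'$, we therefore obtain an irreducible family of good components inside $P$, of dimension at least nine.

By (3.3.1) they sweep out an irreducible variety $Y'\subset Y\cap P$ of dimension seven, which spans $P$. Each of them is a component of a hyperplane section of $Y'$, so the general hyperplane of $P$ occurs. By Bertini's theorem, the general hyperplane section of $Y'$ is a good component. Since this section is an intersection of two quadrics, so is $Y'$.

The Lefschetz theorem, valid for singular complete intersections, gives $H^6(Y')=\mathbb Qh^3$. So every $\alpha\in H^6(Y)$ is standard on these good components, and $\theta=\alpha_1-\iota^*\alpha_1$ vanishes on them. By (3.2.1), $\alpha$ cannot be a nonzero primitive class of type $(3,3)$. ∎

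**(3.4) Proposition.** *Suppose that $Y$ is LQEL of type 4, or QEL of type 3 with $\operatorname{Sec}Y=\mathbb P(V)$. Let $\alpha\ne0$ be a primitive class of type $(2,2)$. Then through a general point of $Y$ there are two planes of $Y$ on which $\alpha$ has different degrees.*

*Proof.* In type 4, $\Sigma$ is a smooth four-dimensional quadric and $\iota$ exchanges its two families of planes. By (3.2.1), $\alpha_1\ne\iota^*\alpha_1$ on $\Sigma$, so $\alpha$ distinguishes these families. The quadrics $\Sigma$ cover a dense subset of $Y$.

In type 3, take a general line $\lambda\subset\mathbb P(V)$. It misses $Y$, and $\mathcal Y=\sigma^{-1}(\lambda)$ is a smooth fourfold with $\int_{\mathcal Y}\theta^2\ne0$ by (3.2). The quotient $\mathcal Y/\iota$ maps finitely and birationally onto a family of linear spaces over $\lambda$. So it is a $\mathbb P^3$-bundle, and the branch divisor is a smooth family of quadric surfaces.

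Write the local equation of this divisor as $q_0+tq_1+\cdots$. Smoothness means that $q_1$ has no zero on the singular locus of $q_0$, which is therefore at most a point. Hence each fibre of $\mathcal Y\to\lambda$ is a smooth quadric or a cone over a smooth quadric surface.

These fibres have no odd cohomology. If $\theta$ vanished on all of them, it would lie in the second step of the Leray filtration over the curve $\lambda$, and $\theta^2$ would be zero. The anti-invariant class $\theta$ does vanish on the smooth fibres, where $H^4=\mathbb Qh^2$. So it is nonzero on one of the cones. There $H^4$ is detected by the two families of planes, which $\iota$ exchanges. Thus $\alpha$ distinguishes the images of these planes in $Y$.

Since $\lambda$ is general, such cones occur over a dense open subset of a hypersurface of $\mathbb P(V)$. Their union has codimension one in $\mathcal S$ and is $\iota$-invariant. If $p_1$ mapped it into a proper closed set $Y_0\subset Y$, it would lie over $Y_0\times Y_0$, whose preimage has codimension at least two. So the images of these cones cover a dense subset of $Y$. ∎

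## 4. Defect three and four

Until (4.4), $X$ is cyclic with $k\ge3$. Then $n\ge7$ and $r\ge4$. By (2.2) and (3.2) we have $\delta(\mathcal L)\le4$, that is,
$$\operatorname{codim}\operatorname{Sec}\mathcal L=\delta(\mathcal L)-k\le4-k .\tag{4.0}$$

**(4.1) Lemma.** *$X$ carries a nonzero primitive class of type $(2,2)$ or $(3,3)$.*

*Proof.* Otherwise $\mathrm{ch}_j(T_X)$ is standard for $j\le3$, by the Lefschetz decomposition. We argue as in [AC]. Let $\pi:\mathcal P\to\mathcal L$ be the universal line, $s$ the section given by $x$, and $\mathrm{ev}:\mathcal P\to X$ the evaluation map. Lines through $x$ are free, so
$$T_{\mathcal L}=R\pi_*\big((\mathrm{ev}^*T_X/T_\pi)(-s)\big).$$
Now $\mathcal P$ is the projectivization of an extension of $\mathcal O_{\mathcal L}(-1)$ by $\mathcal O_{\mathcal L}$. The classes $s$ and $c_1(T_\pi)$ lie in the ring generated by $\mathrm{ev}^*h$ and $\pi^*h$, and $\pi_*$ sends this ring to standard classes. By Grothendieck–Riemann–Roch, $\mathrm{ch}_2(T_{\mathcal L})$ is standard. Then so is $\mathrm{ch}_2(\mathcal N)$, against (2.2). ∎

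**(4.2) Proposition.** *Either $\mathcal L$ is LQEL of type 4, or it is QEL of type 3 with $\operatorname{Sec}\mathcal L=\mathbb P^{n-1}$.*

*Proof.* We use conics as in [HK] and [IR2]. Let $\ell_1,\ell_2$ be general lines through $x$, with directions $v_1,v_2\in\mathcal L$. Put $C_0=\ell_1\cup\ell_2$ and choose $y_j\in\ell_j\setminus\{x\}$. Both lines are free, so $H^1(C_0,T_X)=0$. The values at $x$ of the sections of $T_X|_{\ell_j}$ vanishing at $y_j$ fill $\hat T_{v_j}\mathcal L$. By Terracini's lemma,
$$h^1\big(C_0,T_X(-y_1-y_2)\big)=\operatorname{codim}\operatorname{Sec}\mathcal L .$$

Hence $C_0$ belongs to an irreducible family of dimension $2i+n-3$ whose general member is a smooth conic. The pairs of points on these conics fill an irreducible symmetric subvariety $D\subset X\times X$ of codimension
$$\epsilon\le\operatorname{codim}\operatorname{Sec}\mathcal L\le1.$$
The plane of $C_0$ is not contained in $X$, since $\mathcal L$ is not linear. The same then holds for the general conic.

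Apply Section 3 to $X\subset\mathbb P(V)$. Take a general point $(y_1,y_2,z)\in\mathcal S_D$, and let $F$ be the component through it of the fibre of $\sigma|_{\mathcal S_D}$. Let $\bar F$ and $\bar y$ be the images of $F$ and of this point in $\mathbb P(V/z)$.

The conics through $y_1,y_2$ move in dimension $2i-n-1+\epsilon=k+1+\epsilon$. On each of them, the pairs collinear with $z$ form an irreducible curve in $F$, which maps onto a line through $\bar y$. Each line arises from finitely many conics. Together with (4.1) and (3.2), this gives
$$k+2+\epsilon\le\dim F\le6 .\tag{4.2.1}$$

Suppose first that $\epsilon=0$, so that $\dim F=\delta(X)$. If $\delta(X)=k+2=2i-n$, then $X$ is LQEL by (3.1.2). By (0.4), $\mathcal L$ is then QEL of type $k$ with $\operatorname{Sec}\mathcal L=\mathbb P^{n-1}$, as required. Otherwise $k=3$ and $\delta(X)=6=2i-n+1$. By (3.2) the class in (4.1) has type $(3,3)$, and this contradicts (3.3).

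Suppose now that $\epsilon=1$. Then $k=3$, $\delta(\mathcal L)=4$ and $\dim F=6$. The lines through $\bar y$ found above fill $\bar F$. Since $\bar y$ is a general point of $\bar F$, we get $\bar F=\mathbb P^6$. So $Q=p_1(F)$ is an irreducible hypersurface in a $\mathbb P^7$ containing $z$. By Bertini's theorem, the preimage in $Q$ of a general line of $\bar F$ is irreducible and reduced. It contains a conic, so $Q$ is a quadric.

Thus the general conic of the family lies on a six-dimensional quadric contained in $X$. By specialization, $C_0$ is a plane section of a possibly degenerate quadric $Q_0\subset X$ of dimension six. In affine coordinates centred at $x$ on its $\mathbb P^7$, write $Q_0=\{l+q=0\}$ with $l$ linear and $q$ quadratic. The directions satisfying $l=q=0$ belong to $\mathcal L$.

Choose a $\mathbb P^5$ of directions inside $\{l=0\}$ and containing the line $\overline{v_1v_2}$. On it, $q$ defines a quadric contained in $\mathcal L$, which meets that line exactly in $v_1$ and $v_2$. A general point of $\overline{v_1v_2}$ is general in $\operatorname{Sec}\mathcal L$, and the general line through it in this $\mathbb P^5$ is secant to $\mathcal L$. As $\delta(\mathcal L)=4$, (3.1.1) shows that $\mathcal L$ is LQEL of type 4. ∎

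**(4.3) Proposition.** *$X$ is $\mathbb S\subset\mathbb P^{15}$ or a smooth hyperplane section of it.*

*Proof.* Let $M$ be the variety of lines of $\mathcal L$ through a general point. By (4.2) and (0.4), it is QEL of type $\delta(\mathcal L)-2$ and its secant variety is the ambient space.

Let $\alpha$ be the primitive class given by (2.2). Pulling it back to the universal line over $M$ and pushing it forward gives a divisor class on $M$. Its degree on a line of $M$ is the degree of $\alpha$ on the corresponding plane. By (3.4) this class distinguishes two lines, so $M$ has Picard number at least two.

By (0.5) and (0.6), $\mathcal L$ is isomorphic to $G(2,b+3)$ if $\delta(\mathcal L)=4$, and to a smooth hyperplane section of it if $\delta(\mathcal L)=3$. Since $\operatorname{Pic}\mathcal L=\mathbb Zh$, the class $h$ is the Plücker class. Now $\mathrm{ch}_2(\mathcal N)=-\mathrm{ch}_2(\hat T\mathcal L)$ vanishes on a plane by (2.2), so $b=2$ by (2.4).

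Hence $h^0(\mathcal L,h)=r+4$, and $e\le3$ because $\mathcal L$ is nondegenerate. Recall that $r=e+k-1$ and $k\le\delta(\mathcal L)$. If $r=6$ we get $(e,k)=(3,4)$, and if $r=5$ we get $(e,k)=(3,3)$. Thus $n\in\{9,10\}$ and $-K_X=(n-2)h$.

By Mukai's classification [Mu], the very ample system $|h|$ embeds such a manifold as a complete intersection, as $\mathbb S$, or as a hyperplane section of $\mathbb S$. Nonlinear complete intersections have defect zero [E1], and the defect is unchanged by isomorphic projection. So one of the last two cases holds, and $N\le n+5$. Then $3n>2(N-1)$, and $X$ is linearly normal by Zak's theorem [Z]. ∎

Now drop the assumption that $X$ is cyclic, and consider the contraction of (0.2). If its general fibre is not linear, we can apply (2.3) and (4.3) to this fibre in its linear span. This gives $k+\dim W\le4$ and identifies the fibre. We have proved the following.

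**(4.4) Theorem.** *Let $X\subsetneq\mathbb P^N$ be a smooth irreducible nondegenerate complex projective variety of dimension $n$ and defect $k\ge3$. Then one of the following holds:*

*(4.4.1) $X$ is a scroll, with fibres $\mathbb P^{(n+k)/2}$, over a smooth variety of dimension $(n-k)/2$;*

*(4.4.2) $k=4$ and $X$ is the spinor tenfold $\mathbb S\subset\mathbb P^{15}$;*

*(4.4.3) $k=3$ and $X\subset\mathbb P^{14}$ is a smooth hyperplane section of $\mathbb S$;*

*(4.4.4) $k=3$, $n=11$, and $X$ maps onto a smooth curve with general fibre $\mathbb S\subset\mathbb P^{15}$.*

*In particular, if $X$ is not a scroll, then $\dim X^\vee\ge N-5$.*

The varieties in (4.4.2) and (4.4.3) are QEL of types 6 and 5. So we also have:

**(4.5) Corollary.** *The conjecture of [IR3], that a cyclic manifold of positive defect is LQEL, holds for $k\ge3$.*

**(4.6) Examples.** Every case of (4.4) occurs, see [T].

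**(a)** For $a>b\ge1$, the Segre variety $\mathbb P^a\times\mathbb P^b$ has defect $a-b$.

**(b)** The tenfold $\mathbb S$ is self-dual, so it has defect four. Its smooth hyperplane sections have defect three.

**(c)** The Segre product $\mathbb P^1\times\mathbb S$ has defect three.

## 5. Final remarks

**(5.1)** Suppose that $k>0$ and $n>2\operatorname{codim}X$. Then $X$ is cyclic by the Barth–Larsen theorem, and $k\ge3$ by the inequality of Zak and Fedorov quoted in the Introduction. Neither variety in (4.3) has such a small codimension. This recovers, over $\mathbb C$, the duality defect theorem of [F].

**(5.2)** By (0.2) and (4.4), a manifold of positive defect which is not a scroll has a contraction whose base has dimension at most $4-k$. The general fibre is $\mathbb S$, a hyperplane section of $\mathbb S$, or a cyclic manifold of defect one or two. The classification of these last manifolds remains open. Proposition (2.1) holds for them, but it is a single numerical relation for $k=2$ and is empty for $k=1$. Going further along these lines would require describing the jumping set $\mathcal J$ in codimension two and three.
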